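\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}

\title[Schmidt's theorem for algebraic numbers, $\pi$, and logarithms]
{Schmidt's Theorem for Algebraic Numbers, Algebraic Multiples of $\pi$,
and Logarithms}
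\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Schmidt's inequality for linear forms with real algebraic
coefficients keeps its optimal exponent when one adjoins coefficients
$\gamma\pi+\log\alpha$, with $\gamma$ real algebraic and $\alpha$ positive
rational. Nothing is assumed about the conjugates of the algebraic numbers.
For example,
\[
 \bigl|h_0+h_1\sqrt[3]{2}+h_2\pi+h_3\log2\bigr|
 \geq C(\varepsilon)\,|h_1h_2h_3|^{-1-\varepsilon}
\]
for all integers with $h_1h_2h_3\neq0$. It follows that every nonzero real
algebraic multiple of $\pi$ has irrationality measure exactly $2$. Every real
algebraic translate of $\pi$ has measure at most $3$, and every fractional
linear image of $\pi$ with real algebraic coefficients has measure at most $4$,
whatever the degrees. The constants are not effective.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:introduction}

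The irrationality measure $\mu(\xi)$ of a real irrational number $\xi$ is the
supremum of the exponents $\mu$ for which $|\xi-p/q|<q^{-\mu}$ has infinitely
many rational solutions. Explicit integrals give effective upper bounds for
$\mu(\pi)$. The most recent are $7.1032\ldots$, due to Zeilberger and Zudilin
\cite{ZZ}, $7.1018\ldots$, due to Bai \cite{Bai}, and $6.0446$, due to Moor and
Rieck \cite{MR}. A preprint of OpenAI \cite{OAI} proved, ineffectively, that
$\mu(\pi)=2$. This is the analogue for $\pi$ of Roth's theorem \cite{Roth}.

For algebraic numbers, Roth's theorem is the first case of Schmidt's theorem on
linear forms \cite{Schmidt}. The corresponding question for $\pi$ is whether it
is in generic position with respect to all real algebraic numbers, and not only
with respect to the rationals.

The method of \cite{OAI} was carried over to logarithms of rational numbers by
Liu, Jiang and Zhang \cite{LJZ}, and to linear forms in such logarithms by
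Chudnovsky \cite{ChLinear}. Algebraic irrationalities raise a new difficulty.
The interpolation determinant then lies in a number field, and it has to be
small at every embedding, whereas the assumed approximation concerns only one.
Chudnovsky \cite{ChValues} obtains the sharp exponent when the conjugates match,
as they do for $\pi/\sqrt D$ with $D$ rational. For a general algebraic
multiplier his bound grows with the degree. The bounds of \cite{ChRank,CC} for
logarithms of algebraic numbers grow with the rank of a group generated by
conjugates. Baker's theory \cite{Baker} covers all these linear forms, but with
large exponents.

Our principal result removes this loss for algebraic numbers and algebraic
multiples of $\pi$. For $h=(h_0,\ldots,h_n)\in\Z^{n+1}$ put
\[
 H(h)=\max\{1,|h_1|,\ldots,|h_n|\},
 \qquad
 \Pi(h)=\prod_{k=1}^n\max\{1,|h_k|\}.
\]

\begin{theorem}[Optimal product inequality]\label{thm:main}
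Let $\{1,\ldots,n\}$ be the disjoint union of $\cA$ and $\cT$, and let
$\eta_1,\ldots,\eta_n$ be real numbers with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The $\eta_k$ with $k\in\cA$ are algebraic, and together with $1$ they are
linearly independent over $\Q$.
\item The $\eta_k$ with $k\in\cT$ are linearly independent over $\Q$, and
\[
 \eta_k=\gamma_k\pi+\log\alpha_k\qquad(k\in\cT),
\]
where $\gamma_k$ is real algebraic and $\alpha_k$ is positive rational. The
values $\gamma_k=0$ and $\alpha_k=1$ are allowed.
\end{enumerate}
Then for every $\varepsilon>0$ there is $C>0$ such that
\begin{equation}\label{eq:main}
 |h_0+h_1\eta_1+\cdots+h_n\eta_n|\;\Pi(h)\geq C\,H(h)^{-\varepsilon}
\end{equation}
for all nonzero $h\in\Z^{n+1}$.
\end{theorem}

In particular the linear form is at least $CH(h)^{-n-\varepsilon}$ in absolute
value, and Dirichlet's theorem shows that $n$ cannot be lowered. The case
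$\cT=\varnothing$ is Schmidt's theorem; it is reproved along the way and is not
used as an input. The case $n=1$, $\eta_1=\pi$ is the theorem of \cite{OAI}.
When $\cA=\varnothing$ and all $\gamma_k$ vanish, we obtain the theorem of
\cite{ChLinear} with $\Pi(h)$ in place of $H(h)^n$.

The theorem has three direct consequences. Write $\|\cdot\|$ for the distance
to the nearest integer.

\begin{corollary}[Algebraic multiples]\label{cor:multiples}
For every nonzero real algebraic number $\gamma$, one has $\mu(\gamma\pi)=2$.
\end{corollary}

\begin{corollary}[Simultaneous approximation]\label{cor:simultaneous}
Under the hypotheses of Theorem~\ref{thm:main}, for every $\varepsilon>0$ there
is $C>0$ such that
\begin{equation}\label{eq:simultaneous}
 q^{1+\varepsilon}\,\|q\eta_1\|\cdots\|q\eta_n\|\geq C
 \qquad(q=1,2,\ldots).
\end{equation}
In particular, $q^{1+\varepsilon}\|q\pi\|\,\|q\theta\|$ is bounded away from
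zero for every real algebraic irrational $\theta$.
\end{corollary}

\begin{corollary}[Bounds independent of the degree]\label{cor:uniform}
Let $\theta,\gamma,a,b,c,d$ be real algebraic numbers with $\gamma\neq0$ and
$ad\neq bc$, and let $\alpha\neq1$ be a positive rational. Then
\[
 \mu(\theta+\gamma\pi)\leq3,\qquad
 \mu(\theta+\log\alpha)\leq3,\qquad
 \mu(\gamma\log\alpha)\leq3,\qquad
 \mu\Bigl(\frac{a\pi+b}{c\pi+d}\Bigr)\leq4 .
\]
\end{corollary}

The architecture of the proof comes from \cite{OAI}: many approximations with
widely separated heights, jets of weighted order along logarithmic leaves, and
an interpolation determinant in the sense of Laurent \cite{Laurent}. The idea of
enlarging the set of centers until the determinant is small at every embedding
is due to Chudnovsky \cite{ChRank}.

Our additional ingredient is to tensor the whole construction with the ring of
integers $\cO_K$ of a number field $K$ containing all the algebraic data. For
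the torus this is Serre's tensor construction. Its periods then form an
$\cO_K$-module, so one and the same center can be lifted to the logarithmic leaf
in a different way for each embedding of $K$. The algebraic coefficients are
treated similarly, by centers indexed by a box in a free $\cO_K$-module. The
degree of $K$ multiplies every count in the same way and cancels from the
exponent. The product $\Pi(h)$ is obtained by splitting the matrix into a small
part and a part of low rank, using one threshold for each coefficient.

Section~\ref{sec:reduction} puts the hypothetical exceptional vectors in general
position. Section~\ref{sec:interpolation} proves the interpolation theorem that
makes the determinant nonzero. Sections~\ref{sec:arithmetic}
and~\ref{sec:analytic} bound the determinant from below and from above.
Section~\ref{sec:parameters} selects the parameters and deduces the results
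stated above.

Some natural questions are not settled here. The constant in \eqref{eq:main} is
ineffective, so the effective bounds of \cite{Bai,MR} are not superseded. The
bounds of Corollary~\ref{cor:uniform} fall short of the expected value $2$; for
instance, we do not prove that $\mu(\pi+\sqrt2)=2$. The argument gives nothing
for $\pi^2$, and it does not decide whether $\pi$ is an $S$-number in Mahler's
classification.

\section{The exceptional vectors}\label{sec:reduction}

We prove Theorem~\ref{thm:main} by induction on $n$, the case $n=0$ being
trivial. From now on $n\geq1$, the theorem is assumed for $n-1$ numbers, and it
is assumed to fail for $\eta_1,\ldots,\eta_n$ and some $\varepsilon>0$. Put
\[
 r=|\cA|,\qquad s=|\cT|,\qquad L(h)=h_0+h_1\eta_1+\cdots+h_n\eta_n .
\]

\subsection{Normalization}

Multiplying all $\eta_k$ by a positive integer preserves the hypotheses, and the
conclusion for the new numbers implies it for the old ones. We may therefore
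assume that
\begin{equation}\label{eq:integrality}
 \eta_k\quad(k\in\cA)
 \qquad\text{and}\qquad
 \gamma_k'=\frac{\gamma_k}{2\sqrt{-1}}\quad(k\in\cT)
\end{equation}
are algebraic integers.

There is a sequence $\mathcal S$ of nonzero integer vectors with
\begin{equation}\label{eq:exceptional}
 H(h)\longrightarrow\infty,
 \qquad |L(h)|\,\Pi(h)\leq H(h)^{-\varepsilon}.
\end{equation}
Indeed, if $L$ vanishes at a nonzero vector, take its multiples. Otherwise
$|L(h)|$ is bounded below when $H(h)$ is bounded, and \eqref{eq:exceptional}
follows from the failure of \eqref{eq:main}.

Pass to a subsequence along which $\log\max\{1,|h_k|\}/\log H(h)$ converges for
each $k\geq1$, and let $\nu_k$ be the limit plus $\varepsilon/(4n)$. Renumber the
$\eta_k$ so that $\nu_1\geq\cdots\geq\nu_n>0$, and put
\begin{equation}\label{eq:kappa}
 \kappa=\nu_1+\cdots+\nu_n+\frac\varepsilon4,
 \qquad \nu_{n+1}=-\kappa .
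\end{equation}
After finitely many terms are discarded, every $h\in\mathcal S$ satisfies
\begin{equation}\label{eq:sizes}
 |h_k|\leq e^{\nu_kw}\quad(1\leq k\leq n),
 \qquad |L(h)|\leq e^{\nu_{n+1}w},
 \qquad\text{where } w=\lceil\log H(h)\rceil .
\end{equation}

\subsection{Absence of fixed relations}

\begin{lemma}[General position]\label{lem:relations}
Let $y\in\Z^{n+1}$ be nonzero. Suppose that $y$ is supported in $\cT$, or that
it is supported in $\cA$, or that it is supported in $\{0\}\cup\cA$ and all
$\alpha_k$ equal $1$. Then only finitely many $h\in\mathcal S$ satisfy
$y\cdot h=0$.
\end{lemma}

\begin{proof}
We show that, on the hyperplane $y\cdot h=0$, a fixed nonzero multiple of $L(h)$
is a linear form of the kind considered in Theorem~\ref{thm:main}, in $1$ and
$n-1$ further numbers. Its coefficient vector will be nonzero, and the
coefficients of those $n-1$ numbers will be among $h_1,\ldots,h_n$. The
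induction hypothesis then gives $|L(h)|\Pi(h)\geq CH(h)^{-\varepsilon/2}$, which
contradicts \eqref{eq:exceptional} for large $H(h)$.

If $y$ is supported in $\cT$ or in $\cA$, choose $k$ with $y_k\neq0$ and write
\[
 y_kL(h)=y_kh_0+\sum_{l\neq0,k}h_l\,(y_k\eta_l-y_l\eta_k).
\]
The new numbers satisfy (i) and (ii).

In the remaining case $y_0\neq0$ and all $\alpha_k=1$, so that
\[
 y_0L(h)=\sum_{k\in\cA}h_k\,(y_0\eta_k-y_k)+\sum_{k\in\cT}h_k\,y_0\gamma_k\pi .
\]
If $\cA\neq\varnothing$, divide by one of the numbers $y_0\eta_k-y_k$; these are
algebraic and linearly independent over $\Q$. If $\cA=\varnothing$, divide by
$y_0\gamma_1\pi$, which leaves a form with algebraic coefficients.
\end{proof}

\section{Interpolation along logarithmic leaves}\label{sec:interpolation}

This section is purely geometric, and its notation is independent of
Section~\ref{sec:reduction}. The result is a Dyson lemma in several variables,
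in the tradition of \cite{EV,Nakamaye}, and its proof follows the plan of
\cite{OAI,ChValues,ChLinear}. The versions proved in those three papers concern
one-dimensional leaves or rational slopes. We need irrational slopes in several
dimensions, so we give a complete proof.

\subsection{The statement}

Let $N\geq0$ and $m\geq1$, and let $G=(\C^\times)^N\times\C^m$ have coordinates
$Y_1,\ldots,Y_N$ and $X_1,\ldots,X_m$. Fix linear forms
$\ell_i(z)=\sum_j\ell_{ij}z_j$ on $\C^N$, for $1\leq i\leq m$. At a point
$(y,c)\in G$ we use the local coordinates $(t,u)$ defined by
\begin{equation}\label{eq:chart}
 Y_j=y_j(1+t_j),\qquad X_i=c_i+\ell_i\bigl(\log(1+t)\bigr)+u_i ,
\end{equation}
where the logarithm is taken coordinatewise. Fix positive rationals
$\omega,v,\rho,w_1,\ldots,w_m$. The \emph{degree} of the monomial $Y^jX^a$ and
the \emph{order} of the monomial $t^\mu u^b$ are, respectively,
\[
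 \omega|j|+w\cdot a
 \qquad\text{and}\qquad
 v|\mu|+\frac{w\cdot b}{\rho}.
\]
The degree of a polynomial is the largest degree of its monomials, and the order
of a power series is the smallest order of its monomials. Put
\[
 p=m+N,\qquad \sigma=\frac1{4p},\qquad F=(4p^3)^p\rho^{-m}.
\]

\begin{proposition}[Interpolation]\label{prop:interpolation}
Let $Z\geq1$ and $q\geq0$ be integers. Assume that
\begin{gather}
 2Z(\omega/v)^N\rho^{m-q}\leq1,\qquad \omega>4p^3v,\qquad(1+\sigma)\rho\leq1,
 \label{eq:margins}\\
 w_1>Fv,\qquad w_{i+1}>Fw_i\quad(1\leq i<m).
 \label{eq:separation}
\end{gather}
Take $Z$ distinct points of $G$, called centers, and assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item each nonzero vector of $\Q^N$ is annihilated by at most $q$ of the forms
$\ell_i$;
\item two centers with the same $Y$ have different $X_i$ for every $i$.
\end{enumerate}
Then there are arbitrarily large $D$ for which the polynomials of degree at most
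$D$ realize all possible values of the Taylor coefficients of order less than
$D$, simultaneously at all the centers.
\end{proposition}

Multiplying $\omega,v,w_i$ and $D$ by a common factor changes nothing, so we
assume that $\omega,v,w_i,w_i/\rho$ are integers. We let $\iota$ run over the
indices of all $N+m$ coordinates. For a torus index put
$(W_\iota,V_\iota)=(\omega,v)$, and for the additive index $i$ put
$(W_\iota,V_\iota)=(w_i,w_i/\rho)$.

The vector fields
\begin{equation}\label{eq:frame}
 Y_j\frac{\partial}{\partial Y_j}+\sum_i\ell_{ij}\frac{\partial}{\partial X_i}
 \quad(1\leq j\leq N),
 \qquad
 \frac{\partial}{\partial X_i}\quad(1\leq i\leq m)
\end{equation}
commute and do not raise degrees. In the chart \eqref{eq:chart} they are
$(1+t_j)\partial/\partial t_j$ and $\partial/\partial u_i$. Give the field with
index $\iota$ the \emph{weight} $V_\iota$. A derivative formed from these fields
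then lowers the order by at most its total weight. The dual frame consists of
the forms $d\log Y_j$ and
\[
 du_i=dX_i-\ell_i(d\log Y).
\]

\subsection{Two estimates for one multiplicity}

The next lemma is the usual comparison behind product theorems; see
\cite{Faltings,Nakamaye}. It holds, with the same $p$ and $\sigma$, in any
ambient space of the above kind of dimension at most $p$.

\begin{lemma}[Multiplicity comparison]\label{lem:multiplicity}
Let $T$ be a positive integer. Let $\Sigma\subset G$ be an irreducible
component, of codimension $c\geq1$, of the zero set of a family of polynomials
of degree at most $T$. Suppose that all their derivatives of weight at most
$\sigma T/p$ vanish on $\Sigma$. Let $B$ and $B'$ be sets of indices that select
a basis of the differentials of $\C(\Sigma)$ from the families
$(d\log Y_j,dX_i)$ and $(d\log Y_j,du_i)$, respectively. Then
\begin{equation}\label{eq:multiplicity}
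 \prod_{\iota\notin B}W_\iota\leq(4p^3)^c\prod_{\iota\notin B'}V_\iota .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal generated by the family, and let $e$ be the
length of $\cO_G/\mathfrak a$ at the generic point of $\Sigma$. Near a general
point $o\in\Sigma$, the variety $\Sigma$ is smooth and $\cO_G/\mathfrak a$ has a
filtration with $e$ quotients isomorphic to $\cO_\Sigma$. Let $S$ be a smooth
analytic germ of dimension $c$ through $o$, transversal to $\Sigma$. Its
equations form a regular system of parameters on $\Sigma$, so $\mathfrak a$ has
colength $e$ in $\cO_{S,o}$. We use two such germs.

First let $S$ be swept out by the flows of the fields \eqref{eq:frame} with
indices outside $B'$. In the flow coordinates, every generator of $\mathfrak a$
has vanishing Taylor coefficients up to weight $\sigma T/p$. Thus $e$ is at
least the number of monomials of such weight, which is at least the volume of
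the corresponding simplex:
\[
 e\geq\frac{(\sigma T/p)^c}{c!\prod_{\iota\notin B'}V_\iota}.
\]

Next let $S$ be obtained by fixing the coordinates with indices in $B$. For
$\iota\notin B$, replace the coordinate with index $\iota$ by its value at $o$
plus $\zeta_\iota^{W_\iota}$. The generators become polynomials in $\zeta$ of
ordinary degree at most $T$. They have an isolated common zero at the origin, of
colength $e\prod_{\iota\notin B}W_\iota$. Any $c$ generic linear combinations of
them still have an isolated zero there, so B\'ezout's inequality
\cite[\S12.3]{Fulton} gives
\[
 e\prod_{\iota\notin B}W_\iota\leq T^c .
\]
Since $c!\,(p/\sigma)^c\leq(4p^3)^c$, the lemma follows.
\end{proof}

\subsection{The inequality for curves}

Let $\Gamma$ be a smooth irreducible projective curve with a nonconstant
rational map to $G$. Denote its coordinate functions by $y_j$ and $x_i$, or
collectively by $f_\iota$. Put
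\[
 \deg\Gamma=\sum_{\fp\in\Gamma}
 \max\Bigl\{0,\ \max_\iota\frac{-\ord_\fp f_\iota}{W_\iota}\Bigr\}.
\]
If the point $\fp$ is mapped to a center, use the chart \eqref{eq:chart} at that
center and define the contact
\[
 \chi_\fp=\min\Bigl\{\min_j\frac{\ord_\fp t_j}{v},\
 \min_i\frac{\rho\ord_\fp u_i}{w_i}\Bigr\}.
\]
At all other points put $\chi_\fp=0$.

\begin{lemma}[Contact and degree]\label{lem:curve}
Under the hypotheses of Proposition~\ref{prop:interpolation},
\[
 (1+\sigma)\sum_\fp\chi_\fp\leq\deg\Gamma .
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails.

\emph{Step 1: reduction of the ambient space.}
Choose a maximal set $J$ of torus indices for which the $y_j$, $j\in J$, are
multiplicatively independent modulo constants. There are rationals $\lambda_{jj'}$
such that
\[
 d\log y_j=\sum_{j'\in J}\lambda_{jj'}\,d\log y_{j'}\qquad(1\leq j\leq N).
\]
At a point above a center, the series $\log(1+t_j)$ satisfy the same relations.
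Substituting these relations in $\ell_i$ gives a linear form $\ell_i'$ on $\C^J$
that defines the same series $u_i$ along $\Gamma$.

If $J\neq\varnothing$, each column of $(\lambda_{jj'})$ is a nonzero rational
vector, so by (a) at most $q$ of the $\ell_i'$ are zero. In this case discard
the torus coordinates outside $J$ and the additive coordinates with
$\ell_i'=0$, and project the centers. If $J=\varnothing$, discard the torus
coordinates, together with the centers at which $Y$ differs from its constant
value on $\Gamma$.

These operations do not decrease the contacts or increase $\deg\Gamma$, and the
map remains nonconstant. We keep the notation $G,\ell_i$ for the new data, and
we keep the constants $p,\sigma,F$. There are at most $Z$ centers and at least
$m-q$ additive coordinates, and one of the following holds.
\begin{enumerate}[label=(\Roman*)]
\item There is at least one torus coordinate, no nontrivial monomial in the
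$y_j$ and their inverses is constant, and every $\ell_i$ is nonzero.
\item There is no torus coordinate, and each $X_i$ takes distinct values at the
centers.
\end{enumerate}

\emph{Step 2: a component of high multiplicity.}
Compare the number of conditions for vanishing to order $(1+2\sigma)T$ at all
centers with the number of monomials of degree at most $T$. As $T\to\infty$,
their ratio tends to a limit that is at most
\[
 Z(1+2\sigma)^p(\omega/v)^N\rho^{m-q}<1 ,
\]
by \eqref{eq:margins} and $(1+2\sigma)^p<2$. Hence, for some large $T$, there is
a nonzero polynomial $P$ of degree at most $T$ with order at least
$(1+2\sigma)T$ at every center.

A derivative of $P$ of weight at most $\sigma T$ has at most $T\deg\Gamma$ poles
on $\Gamma$ and at least $(1+\sigma)T\sum\chi_\fp$ zeros. It therefore vanishes
on $\Gamma$. For $0\leq k\leq p$, let $E_k\subset G$ be the zero set of the
derivatives of weight at most $k\sigma T/p$. Choose an irreducible component
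$\Sigma_p$ of $E_p$ containing the image of $\Gamma$, and then components
$\Sigma_k\supset\Sigma_{k+1}$ of $E_k$. Their dimensions lie between $1$ and
$p-1$, so two consecutive ones coincide. This common component $\Sigma$
satisfies the hypotheses of Lemma~\ref{lem:multiplicity}.

\emph{Step 3: one of the forms $du_i$ vanishes on $\Sigma$.}
List the forms $d\log Y_j$ first, and then the $dX_i$ in increasing order of
$i$. Let $B$ select each form that is independent on $\Sigma$ of the preceding
ones. Since $dX_i-du_i$ is a combination of the $d\log Y_j$, the same set $B$
selects a basis from $(d\log Y_j,du_i)$. Moreover, if $i\notin B$, then $du_i$
is a combination of the members of this basis that precede it.

If $B$ contained every additive index, then \eqref{eq:multiplicity} with $B'=B$
would give $\omega\leq4p^3v$, contrary to \eqref{eq:margins}. So some additive
index $i$ lies outside $B$. Suppose that $du_i\neq0$ on $\Sigma$. Then we can
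exchange $i$ for an earlier index $\iota\in B$ and obtain another basis $B'$.
Now \eqref{eq:multiplicity} gives
\[
 \frac{V_i}{V_\iota}
 \leq(4p^3)^c\prod_{\iota'\notin B}\frac{V_{\iota'}}{W_{\iota'}}
 \leq(4p^3)^p\rho^{-m}=F ,
\]
contrary to \eqref{eq:separation}. Hence $dX_i=\ell_i(d\log Y)$ on $\Sigma$.

\emph{Step 4: the contradiction.}
Work on a smooth projective model of $\Sigma$. The form $\ell_i(d\log Y)$ has at
most simple poles, whereas a pole of $X_i$ would give $dX_i$ a pole of order at
least two. Thus $X_i$ is constant on $\Sigma$, and $\ell_i(d\log Y)=0$.

In case (I), take residues. For every prime divisor, the integer vector of the
orders of the $Y_j$ along it lies in the kernel of $\ell_i\neq0$. These vectors
therefore span a proper rational subspace. Consequently some nontrivial monomial
in the $Y_j^{\pm1}$ has neither zeros nor poles. It is constant on $\Sigma$, and
so on $\Gamma$, which is impossible.

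In case (II), the constancy of $x_i$ shows that $\Gamma$ meets only one center
$c$. For a nonconstant coordinate $x_{i'}$ we then have
\[
 \sum_\fp\chi_\fp\leq\frac{\rho}{w_{i'}}\sum_\fp
 \max\{0,\ord_\fp(x_{i'}-c_{i'})\}\leq\rho\deg\Gamma
 \leq\frac{\deg\Gamma}{1+\sigma}.
\]
This contradicts our assumption.
\end{proof}

\subsection{Passage from curves to jets}

\begin{proof}[Proof of Proposition~\ref{prop:interpolation}]
Let $e$ be a common multiple of all the $W_\iota$ and $V_\iota$. The monomials
of degree at most $e$ embed $\C^{N+m}$ as an open subset of a projective variety
$\mathbf P$. Let $\mathcal H=\cO_{\mathbf P}(1)$. For large $k$, every section
of $\mathcal H^k$ comes from a form of degree $k$ on the ambient projective
space, and thus restricts to a polynomial of degree at most $ke$.

Let $\mathcal I$ be the ideal sheaf that is trivial away from the centers and is
generated, in the completed local ring at each center, by the $t_j^{e/v}$ and
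the $u_i^{e\rho/w_i}$. Blow up $\mathcal I$. Let $E$ be the exceptional Cartier
divisor, and write $\mathcal H$ also for the pullback of the hyperplane class.

The class $\mathcal H-(1+\sigma)E$ is nef. Indeed, on a contracted curve
$\mathcal H$ has degree zero and $-E$ has positive degree. On a curve whose
image avoids the centers, $E$ has degree zero. For any other curve, with
normalization $\Gamma$,
\[
 \mathcal H\cdot\Gamma=e\deg\Gamma,\qquad E\cdot\Gamma=e\sum_\fp\chi_\fp ,
\]
and Lemma~\ref{lem:curve} applies.

The class $\mathcal H-\epsilon E$ is ample for small $\epsilon>0$. A positive
combination of a nef class and an ample class is ample
\cite[Corollary~1.4.10]{Lazarsfeld}, so $\mathcal H-E$ is ample. For large $k$,
the cohomology of $k(\mathcal H-E)$ on the blow-up equals that of
$\mathcal H^k\otimes\mathcal I^k$ on $\mathbf P$
\cite[Lemma~5.4.24]{Lazarsfeld}. Serre's vanishing theorem therefore gives
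$H^1(\mathbf P,\mathcal H^k\otimes\mathcal I^k)=0$ for large $k$. Hence the
polynomials of degree at most $ke$ map onto $\cO/\mathcal I^k$. Every element of
$\mathcal I^k$ has order at least $ke$ at each center, so the assertion holds
with $D=ke$.
\end{proof}

\section{The determinant and its arithmetic}\label{sec:arithmetic}

We return to the notation of Section~\ref{sec:reduction}. Let $K\subset\C$ be a
Galois number field, of degree $d$, containing the numbers
\eqref{eq:integrality}. Fix a $\Z$-basis $\beta_1,\ldots,\beta_d$ of $\cO_K$,
and write $x=\sum_lx^{[l]}\beta_l$ for $x\in\cO_K$. Put $N=sd$, and index the
torus coordinates by the pairs $(k,l)$ with $k\in\cT$ and $1\leq l\leq d$.

In this section and the next, positive integers $m,R,v,\omega$ with
$\omega\geq R$ and a rational $\rho\in(0,1)$ are given. We assume that
\eqref{eq:margins} holds with
\begin{equation}\label{eq:Zq}
 Z=R^{(r+1)d},\qquad q=s .
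\end{equation}
These parameters will be chosen in Section~\ref{sec:parameters}.

\subsection{The slopes and the centers}

Choose $h^{(1)},\ldots,h^{(m)}\in\mathcal S$ one after another. Write $h_{ik}$
for the coordinates of $h^{(i)}$, and put $w_i=\lceil\log H(h^{(i)})\rceil$. By
Lemma~\ref{lem:relations}, we can arrange the following, with $w_1$ as large as
we please.
\begin{enumerate}[label=(S\arabic*)]
\item The weights $w_i$ satisfy \eqref{eq:separation}.
\item Any $s$ or fewer of the vectors $(h_{ik})_{k\in\cT}$ are linearly
independent.
\item No $h^{(i)}$ satisfies $y\cdot h^{(i)}=0$ with $y$ as in
Lemma~\ref{lem:relations} and $\max_k|y_k|<R$.
\end{enumerate}
Each step excludes only finitely many elements of $\mathcal S$.

Define the slopes by
\begin{equation}\label{eq:slopes}
 \ell_i(z)=\sum_{k\in\cT}h_{ik}\sum_{l=1}^d\beta_lz_{k,l}.
\end{equation}
Let $\mathcal B$ be the set of tuples $x=(x_k)_{k\in\{0\}\cup\cA}$ of elements of
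$\cO_K$ with $0\leq x_k^{[l]}<R$ for all $k$ and $l$. It has $Z$ elements. The
center attached to $x\in\mathcal B$ is given by
\begin{equation}\label{eq:centers}
 Y_{k,l}=\alpha_k^{x_0^{[l]}},
 \qquad
 X_i=c_i(x):=-\sum_{k\in\{0\}\cup\cA}h_{ik}x_k .
\end{equation}

\begin{lemma}[Admissibility]\label{lem:admissible}
The centers \eqref{eq:centers} are distinct, and conditions \textup{(a)} and
\textup{(b)} of Proposition~\ref{prop:interpolation} hold.
\end{lemma}

\begin{proof}
For a nonzero $z\in\Q^N$, the vector $(\sum_l\beta_lz_{k,l})_{k\in\cT}\in K^s$
is nonzero. By (S2), it is orthogonal to fewer than $s$ of the vectors
$(h_{ik})_{k\in\cT}$. This proves (a).

Suppose that $x\neq x'$ give the same $Y$ and the same $X_i$ for some $i$. For a
suitable $l$, the integers $y_k=x_k^{[l]}-x_k'^{[l]}$ are not all zero. They
define a relation $y\cdot h^{(i)}=0$ supported in $\{0\}\cup\cA$, with
$|y_k|<R$. If some $\alpha_k$ differs from $1$, then $x_0=x_0'$, and $y$ is
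supported in $\cA$. In either case (S3) is violated.
\end{proof}

Form the matrix whose rows are indexed by triples $(x,\mu,b)$ and whose columns
are indexed by pairs $(j,a)$, subject to
\[
 x\in\mathcal B,\qquad v|\mu|+\frac{w\cdot b}{\rho}<D,
 \qquad \omega|j|+w\cdot a\leq D .
\]
Its entry is the coefficient of $t^\mu u^b$ in the expansion of $Y^jX^a$ in the
chart \eqref{eq:chart} at the center $x$. All entries belong to $K$. The number
$M$ of rows satisfies
\begin{equation}\label{eq:rows}
 M\sim\frac{R^{(r+1)d}\rho^m\,D^{m+N}}{(m+N)!\;v^Nw_1\cdots w_m}
 \qquad(D\to\infty).
\end{equation}
By Proposition~\ref{prop:interpolation}, the rows are linearly independent for
arbitrarily large $D$. For each such $D$, select $M$ columns forming an
invertible matrix $\mathcal M$, and put $\Delta=\det\mathcal M\in K^\times$.

\subsection{The lower bound}

Let $Q\geq1$ be a common denominator of the $\alpha_k$.

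\begin{proposition}[Arithmetic estimate]\label{prop:lower}
There is $\tau\in\Gal(K/\Q)$ such that
\begin{equation}\label{eq:lower}
 \boxed{\log|\tau\Delta|\geq-\varepsilon_1MD,}
 \qquad
 \varepsilon_1=\frac{R\log Q}{\omega}+\frac{2}{\rho v}+\frac2{w_1}.
\end{equation}
\end{proposition}

\begin{proof}
Put $T_i=\lceil w_i/(\rho v)\rceil$. In the expansion of $X_i$, delete from each
logarithm the terms of exponent greater than $T_i$. The deleted series $e_i(t)$
has order at least $w_i/\rho$. Hence the substitution $u_i\mapsto u_i+e_i(t)$
acts on power series modulo those of order at least $D$. It sends $t^\mu u^b$ to
itself plus terms with smaller $|b|$, so it has determinant one. The truncation
therefore does not change $\Delta$.

After truncation, the column $(j,a)$ has entries in $\cO_K$ once it is
multiplied by
\[
 Q^{R|j|}\prod_{i=1}^m\lcm(1,\ldots,T_i)^{a_i}.
\]
We have $\log\lcm(1,\ldots,T)\leq2T$, $|j|\leq D/\omega$, and
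$\sum_ia_iT_i\leq D/(\rho v)+D/w_1$. So this multiplier is at most
$e^{\varepsilon_1D}$. Thus $\Delta$ becomes a nonzero algebraic integer on
multiplication by a positive integer not exceeding $e^{\varepsilon_1MD}$. Some
conjugate of a nonzero algebraic integer has absolute value at least one.
\end{proof}

\section{The analytic estimate at every embedding}\label{sec:analytic}

Fix an arbitrary $\tau\in\Gal(K/\Q)$. The constants $c_1,c_2,c_3\geq1$ below
depend only on the numbers $\eta_k,\gamma_k,\alpha_k$ and on the basis of
$\cO_K$. In particular, they do not depend on $m$, $R$ or the vectors $h^{(i)}$.

\subsection{Lifting the centers}

For $x\in\mathcal B$, define $z(x)\in\C^N$ and $x_k^*\in\cO_K$ by
\begin{align}
 z(x)_{k,l}&=x_0^{[l]}\log\alpha_k
 +2\pi\sqrt{-1}\,\bigl(x_0\,\tau^{-1}\gamma_k'\bigr)^{[l]}
 &&(k\in\cT),\label{eq:lift}\\
 x_k^*&=x_k-x_0\,\tau^{-1}\eta_k &&(k\in\cA).\label{eq:label}
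\end{align}
The second term of \eqref{eq:lift} is a period, by \eqref{eq:integrality}. Thus
$e^{z(x)}$ is the torus part of the center $x$, whichever $\tau$ was chosen.
This freedom in the choice of the logarithm is the point of the construction.

Put
\[
 \psi_k=\sum_{l=1}^d\tau(\beta_l)z_{k,l}\quad(k\in\cT),
 \qquad
 \psi_k=-\tau(x_k^*)\quad(k\in\cA),
 \qquad
 \psi_{n+1}=-\tau(x_0),
\]
and set $h_{i,n+1}=L(h^{(i)})$. For $k\in\cT$, the function $\psi_k$ depends
only on the block $(z_{k,l})_l$ of the variable $z\in\C^N$. The other $\psi_k$
depend only on $x$.

\begin{lemma}[The conjugate chart]\label{lem:conjugate-chart}
With $z=z(x)+\log(1+t)$, the image under $\tau$ of the chart at the center $x$
is
\begin{equation}\label{eq:conjugate-chart}
 Y=e^z,\qquad X_i=u_i+\sum_{k=1}^{n+1}h_{ik}\psi_k .
\end{equation}
\end{lemma}

\begin{proof}
The torus part of the center is rational, which gives the first formula. For
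$k\in\cT$, the value of $\psi_k$ at $z(x)$ is
\[
 \tau(x_0)\log\alpha_k+2\pi\sqrt{-1}\,\tau(x_0)\gamma_k'=\tau(x_0)\eta_k .
\]
Hence, by \eqref{eq:slopes},
\[
 (\tau\ell_i)\bigl(\log(1+t)\bigr)
 =\sum_{k\in\cT}h_{ik}\bigl(\psi_k-\tau(x_0)\eta_k\bigr).
\]
By \eqref{eq:centers} and \eqref{eq:label},
\[
 \tau c_i(x)=-\tau(x_0)h_{i0}
 +\sum_{k\in\cA}h_{ik}\bigl(\psi_k-\tau(x_0)\eta_k\bigr).
\]
In the sum of these two expressions, the coefficient of $-\tau(x_0)$ is
$L(h^{(i)})$.
\end{proof}

We shall use three elementary bounds.
\begin{enumerate}[label=(B\arabic*)]
\item If all $|t_{k,l}|\leq1/2$, then all coordinates of $z(x)+\log(1+t)$ have
absolute value at most $c_1R$.
\item On the polydisc of radius $2c_1R$, one has $|\psi_k|\leq c_2R$ for
$1\leq k\leq n+1$.
\item For each $k\in\cA$, the number $x_k^*$ takes at most $c_3R^d$ values as
$x$ runs over $\mathcal B$.
\end{enumerate}

\subsection{Expansion along chains}

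Expand $X^a$ in \eqref{eq:conjugate-chart}, taking the terms $k=1,\ldots,n+1$ in
turn. The entry of $\tau\mathcal M$ in row $(x,\mu,b)$ and column $(j,a)$ is the
coefficient of $t^\mu$ in
\begin{equation}\label{eq:chains}
 e^{j\cdot z}\sum_{a=c^{0}\geq c^{1}\geq\cdots\geq c^{n+1}=b}\
 \prod_{k=1}^{n+1}\binom{c^{k-1}}{c^{k}}
 \prod_{i=1}^m(h_{ik}\psi_k)^{c_i^{k-1}-c_i^{k}} .
\end{equation}
Here the $c^k$ are multi-indices in $\Z_{\geq0}^m$, ordered coordinatewise.

By \eqref{eq:sizes}, the product of the powers of the $h_{ik}$ in the term
belonging to a given chain has absolute value at most $e^{\Phi}$, where
\begin{equation}\label{eq:Phi}
 \Phi=\sum_{k=1}^{n+1}\nu_k\,w\cdot(c^{k-1}-c^{k})
 =\nu_1\,w\cdot a-\sum_{k=1}^n(\nu_k-\nu_{k+1})\,w\cdot c^{k}
 +\kappa\,w\cdot b .
\end{equation}
The first expression shows that $\Phi\leq\nu_1D$ for every chain.

The remaining factors are harmless. The products of binomial coefficients sum to
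at most $(n+2)^{|a|}$. On the polydisc of radius $2c_1R$, the powers of the
$\psi_k$ contribute at most $(c_2R)^{|a|}$, and the exponential contributes at
most $e^{2c_1R|j|}$. Cauchy's estimate for the coefficient of $t^\mu$ costs a
factor $2^{|\mu|}$. The product of these four bounds is at most
$e^{\varepsilon_2D}$, where
\begin{equation}\label{eq:epsilon-two}
 \varepsilon_2=\frac{\log2}{v}+\frac{2c_1R}{\omega}
 +\frac{\log((n+2)c_2R)}{w_1}.
\end{equation}
In particular, every entry of $\tau\mathcal M$ has absolute value at most
$e^{(\nu_1+\varepsilon_2)D}$.

\subsection{A small matrix plus a matrix of low rank}

Let $\lambda_1,\ldots,\lambda_n$ be positive numbers for which
\begin{equation}\label{eq:gain}
 g:=\sum_{k=1}^n(\nu_k-\nu_{k+1})\lambda_k-\nu_1-\kappa\rho>0 .
\end{equation}
Put
\begin{equation}\label{eq:zeta}
 E=\frac{2(\nu_1+g)}{\log2},
 \qquad
 \zeta=c_3^n\bigl((1+E)\,v\,(m+N)\bigr)^N
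 \sum_{k=1}^nR^{-(n+1-k)d}\Bigl(\frac{\lambda_k}{\rho}\Bigr)^m .
\end{equation}
From here on, $o(1)$ refers to $D\to\infty$ with all other data fixed.

\begin{lemma}[Decomposition]\label{lem:decomposition}
One can write $\tau\mathcal M=\mathcal M'+\mathcal M''$, where
$\rank\mathcal M'\leq(\zeta+o(1))M$ and every entry of $\mathcal M''$ has
absolute value at most $(1+4^N)e^{(\varepsilon_2-g)D}$.
\end{lemma}

\begin{proof}
Consider first the chains with $w\cdot c^k>\lambda_kD$ for all $1\leq k\leq n$.
We have $w\cdot a\leq D$, $w\cdot b<\rho D$ and $\nu_k\geq\nu_{k+1}$. Thus
\eqref{eq:Phi} gives $\Phi\leq-gD$. These chains contribute at most
$e^{(\varepsilon_2-g)D}$ to each entry, and we put their contribution in
$\mathcal M''$.

Classify every other chain by the \emph{largest} $k\leq n$ with
$w\cdot c^k\leq\lambda_kD$, and by the value $c=c^k$. This places no restriction
on $c^1,\ldots,c^{k-1}$, and we sum over them. The part of \eqref{eq:chains}
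belonging to $(k,c)$ is then a product of two factors. The first is a polynomial
in $z$ that depends on the row but not on the column. The second is the $(j,a)$
coordinate of a vector-valued function $\mathbf F$, namely
\begin{equation}\label{eq:vector-function}
 \mathbf F_{j,a}(z)=\binom ac\,e^{j\cdot z}\prod_{i=1}^m
 \Bigl(\sum_{k'\leq k}h_{ik'}\psi_{k'}\Bigr)^{a_i-c_i},
\end{equation}
understood to be zero unless $a\geq c$.

Let $s'$ be the number of indices $k'\leq k$ in $\cT$. Write $z=(z',z'')$, where
$z'\in\C^{s'd}$ consists of the corresponding blocks, and write $j=(j',j'')$
accordingly. The function $\mathbf F$ depends on the row only through the
$k-s'$ numbers $x_{k'}^*$ with $k'\in\cA$ and $k'\leq k$. It depends on $z''$
only through the exponentials. Expanding in powers of $z'$, we obtain
\begin{equation}\label{eq:taylor}
 \mathbf F(z)=\sum_{j''}\sum_fe^{j''\cdot z''}(z')^f\,\mathbf v_{j'',f},
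\end{equation}
where $\mathbf v_{j'',f}$ is a constant vector supported on the columns with the
given $j''$.

On the polydisc of radius $c_1R$, the terms of \eqref{eq:taylor} with
$|f|\geq ED$ contribute to each coordinate at most
\[
 \sum_{|f|\geq ED}2^{-|f|}\leq4^N2^{-ED/2}
\]
times the maximum of that coordinate on the polydisc of radius $2c_1R$. The
bounds of the preceding subsection were obtained chain by chain on this larger
polydisc. By (B1), these tails, summed over all $(k,c)$, therefore contribute at
most
\[
 4^N2^{-ED/2}e^{(\nu_1+\varepsilon_2)D}=4^Ne^{(\varepsilon_2-g)D}
\]
to each entry. We put them in $\mathcal M''$ as well.

What remains is $\mathcal M'$. Each of its rows is a linear combination of the
vectors $\mathbf v_{j'',f}$ with $|f|<ED$, taken over all $k$, all $c$ and all
values of the relevant $x_{k'}^*$. For a fixed $k$, (B3) and $\omega\geq R$ show
that the number of these vectors is at most
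\[
 (1+o(1))\,\frac{(\lambda_kD)^m}{m!\,w_1\cdots w_m}\,
 (c_3R^d)^{k-s'}\Bigl(\frac DR\Bigr)^{(s-s')d}(ED)^{s'd}.
\]
The exponent of $R$ here is $(k-s)d$, and the exponent of $D$ is $m+N$. Divide
by \eqref{eq:rows}, and use $r+s=n$ and $(m+N)!/m!\leq(m+N)^N$. Summation over
$k$ gives the stated bound for the rank.
\end{proof}

\begin{proposition}[Analytic estimate]\label{prop:upper}
For every $\tau\in\Gal(K/\Q)$,
\begin{equation}\label{eq:upper}
 \boxed{\log|\tau\Delta|\leq
 \bigl(-g+\zeta(\nu_1+g)+\varepsilon_2+o(1)\bigr)MD .}
\end{equation}
\end{proposition}

\begin{proof}
Since $\mathcal M'=\tau\mathcal M-\mathcal M''$, its entries are at most
$(2+4^N)e^{(\nu_1+\varepsilon_2)D}$ in absolute value. Expand
$\det(\mathcal M'+\mathcal M'')$ by multilinearity in the rows. A term that
takes more than $\rank\mathcal M'$ rows from $\mathcal M'$ vanishes. Each of the
other terms is at most
\[
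 M!\,(2+4^N)^M
 \exp\bigl\{(\varepsilon_2-g)DM+(\nu_1+g)D\rank\mathcal M'\bigr\}
\]
in absolute value. There are at most $2^M$ terms, and $\log M=O(\log D)$.
\end{proof}

\section{Selection of the parameters and the irrationality measures}
\label{sec:parameters}

\subsection{Proof of the product inequality}

We choose the parameters in four stages.

\emph{The thresholds.}
Take a rational $\rho<1$ close to $1$, define $\delta>0$ by
$\rho=e^{-(n+1)\delta}$, and put
\[
 \lambda_k=e^{-k\delta-(n+1)\delta^2}\qquad(1\leq k\leq n).
\]
Since $\nu_{n+1}=-\kappa$, we have
\[
 \sum_{k=1}^n(\nu_k-\nu_{k+1})=\nu_1+\kappa,
 \qquad
 \sum_{k=1}^nk(\nu_k-\nu_{k+1})=\nu_1+\cdots+\nu_n+n\kappa .
\]
Substitution in \eqref{eq:gain}, together with \eqref{eq:kappa}, gives
\[
 g=(\kappa-\nu_1-\cdots-\nu_n)\delta+O(\delta^2)
 =\frac{\varepsilon\delta}{4}+O(\delta^2).
\]
Fix $\rho$ so that $\delta<1$ and $g>0$. This also fixes $E$. The field $K$ has
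played no part in this choice.

\emph{The torus weights.}
Fix positive integers $v$ and $\omega_0$ such that
\begin{equation}\label{eq:fixed-errors}
 \frac{2/\rho+\log2}{v}+\frac{\log Q+2c_1}{\omega_0}<\frac g4 .
\end{equation}

\emph{The number of approximations.}
For $m\geq1$ put
\[
 R=\bigl\lceil e^{(\delta-\delta^2)m/d}\bigr\rceil,\qquad \omega=\omega_0R .
\]
As $m\to\infty$, the values \eqref{eq:Zq} and \eqref{eq:zeta} satisfy
\begin{align*}
 Z(\omega/v)^N\rho^{m-q}&=O\bigl(R^{(n+1)d}\rho^m\bigr)
 =O\bigl(e^{-(n+1)\delta^2m}\bigr),\\
 \zeta&=O\Bigl((m+N)^N\sum_{k=1}^ne^{-k\delta^2m}\Bigr).
\end{align*}
Both tend to zero. Also $\omega/v$ grows exponentially in $m$, and
$\sigma=1/(4(m+N))$ tends to zero. We can therefore fix $m$ so that
\eqref{eq:margins} holds and
\begin{equation}\label{eq:small-rank}
 \zeta(\nu_1+g)<\frac g4 .
\end{equation}

\emph{The approximations.}
Choose $h^{(1)},\ldots,h^{(m)}$ satisfying (S1)--(S3), with $w_1$ so large that
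\[
 \frac{2+\log((n+2)c_2R)}{w_1}<\frac g4 .
\]
Together with \eqref{eq:fixed-errors}, this gives
$\varepsilon_1+\varepsilon_2<g/2$.

Now let $D$ tend to infinity through the values supplied by
Proposition~\ref{prop:interpolation}. Comparing \eqref{eq:lower} with
\eqref{eq:upper}, and using \eqref{eq:small-rank}, we obtain
\[
 g\leq\varepsilon_1+\varepsilon_2+\zeta(\nu_1+g)<\frac{3g}{4}.
\]
This contradiction completes the induction and proves
Theorem~\ref{thm:main}. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:multiples}]
With $n=1$ and $\eta_1=\gamma\pi$, inequality \eqref{eq:main} reads
$|q\gamma\pi-p|\geq Cq^{-1-\varepsilon}$. Hence $\mu(\gamma\pi)\leq2$, and
Dirichlet's theorem gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simultaneous}]
Theorem~\ref{thm:main} shows that $1,\eta_1,\ldots,\eta_n$ are linearly
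independent over $\Q$. For any such real numbers, the multiplicative
transference theorem \cite{SW} states that \eqref{eq:main} holds for all
$\varepsilon>0$ if and only if \eqref{eq:simultaneous} holds for all
$\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
We need only consider fractions $p/q$ with $|p|=O(q)$.

Let $\xi$ be $\gamma\pi$ or $\log\alpha$. If $\theta$ is irrational, apply
Theorem~\ref{thm:main} to the pair $(\theta,\xi)$. This gives
$|q\theta+q\xi-p|\geq Cq^{-2-\varepsilon}$, so $\mu(\theta+\xi)\leq3$. If
$\gamma$ is irrational, the pair $(1/\gamma,\log\alpha)$ gives
$|q\log\alpha-p/\gamma|\geq Cq^{-2-\varepsilon}$, so
$\mu(\gamma\log\alpha)\leq3$. When $\theta$ or $\gamma$, respectively, is
rational, the case $n=1$ gives the measure $2$.

For the last assertion, consider
\[
 q(a\pi+b)-p(c\pi+d)=(qb-pd)+(qa-pc)\pi .
\]
Since $ad\neq bc$, the numbers $b$ and $d$ are not both zero, and $qb-pd$ and
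$qa-pc$ do not both vanish. Divide by a nonzero one of $b,d$, choose $\Q$-bases
of the two resulting spans of algebraic numbers, and clear a fixed denominator.
We obtain a linear form as in Theorem~\ref{thm:main} with $n\leq3$, whose
coefficient vector is nonzero and of size $O(q)$. Its absolute value is at least
$Cq^{-3-\varepsilon}$. Division by $q|c\pi+d|$ gives the bound $4$.
\end{proof}

\end{document}
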